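\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{examples}{Examples}
\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\sn}[1]{\langle #1\rangle}
\title{The sharp density bound in the critical problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We determine, up to an absolute constant factor, how many colors may be needed for a representable matroid of given density.

Let $M$ be the matroid of $N$ distinct points spanning a projective space over $\F_q$, and let $r$ be its rank. A \emph{coloring} of $M$ is a linear form that vanishes at none of the points. The number of colorings is the value $\chi(M,q)$ of the characteristic polynomial. For the cycle matroid of a graph they correspond to proper $q$-colorings. The \emph{critical problem} of Crapo and Rota \cite{CR} asks how far the field must be extended before a coloring exists: the \emph{critical exponent} $c(M;q)$ is the least $k$ with $\chi(M,q^k)>0$.

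Aluffi \cite{A} expressed $\chi(M,m)$ as an intersection number $S(m)\cdot\gamma_0$ on a blow-up of projective space. He raised the question of the positivity of $S(m)$ on given classes of matroids, with a view to obtaining coloring theorems. The coloring theorem proved here is stated in terms of the \emph{density}
\[
d(M)=\max_{A\ne\emptyset}|A|/r(A).
\]
By Edmonds' theorem \cite{E}, $\lceil d(M)\rceil$ is the least number of independent sets covering $M$.

A graph of density $d$ can be colored with $\lceil 2d\rceil$ colors, because it has a vertex of small degree. The analogue of such a vertex is a small cocircuit, and matroids of bounded density need not have one: the matroids of good error-correcting codes do not. The argument behind Jaeger's eight-flow theorem \cite{Jae} gives $c(M;q)\le\lceil d\rceil$, which is an exponential number of colors. The true order turns out to be $d\log d$. (Throughout, $\log$ is to base $2$.)

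\begin{theorem*}
There is an absolute constant $C$ such that, if $M$ is represented over $\F_q$ and has density at most $d$, where $d\ge2$ and $q\ge Cd\log d$, then
\[
\chi(M,q)\ \ge\ q^{r}\,(1-C/q)^N\ >\ 0 .
\]
The order $d\log d$ cannot be lowered.
\end{theorem*}

It follows that the largest critical exponent over $\F_q$ at density $d$ is
\[
\log_q d+\log_q\log d+O(1),
\]
with an error bounded independently of $q$, $d$ and the rank.

The same question has been studied for matrices, starting with Alon and Tarsi \cite{AT}. Given $d$ invertible matrices $A_i$ over $\F_q$, is there a vector $x$ such that no $A_ix$ has a zero coordinate? Nagy, Pach and Tomon \cite{NPT} proved that there is, once $q$ exceeds a threshold $Q(d)$. Over a prime field $\F_p$ their argument allows about $\log p/\log\log p$ matrices. Jafari \cite{J} allows $k$ matrices over $\F_{p^k}$, and shows that $Q(d)\ge(\frac14-o(1))\,d\log d$. These are the closest results we know of in the literature, and the number of matrices in them is at most logarithmic in $q$. We allow a constant times $q/\log q$ matrices over every finite field, so that $Q(d)=\Theta(d\log d)$. We also find the order of the smallest irredundant hyperplane covers in each fixed characteristic. The link between these covers and nowhere-zero vectors is due to Szegedy \cite{Sz}.

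The proof does without small cocircuits. In \S2 we project the points from a carefully chosen center, so that a random set of them is reasonably likely to have little to do with any given subspace. In \S3 we deduce a bound on the connected flats of the projection, each counted with its M\"obius number. In \S4 this bound makes an inclusion--exclusion converge.

Each step has a model elsewhere. Passing to a well-behaved piece by optimizing a potential is familiar from the expanders of Koml\'os and Szemer\'edi \cite{KS}. We count flats by assigning to them disjoint and not too unlikely events. This is the scheme of the converse to the Peierls argument found by Easo, Severo and Tassion \cite{EST} for cutsets in graphs. The last step is a maximum principle of Kirkwood--Salsburg type \cite[Chapter 4]{R}; compare Sokal's use of cluster expansions for chromatic polynomials \cite{So}.

Two limitations should be stated. Our method is probabilistic and does not use the geometry of Aluffi's variety. Our constant is also enormous, so nothing follows about small numbers of colors, such as four.

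The precise statements and examples are collected in \S1. Sections 3 and 4 use from \S2 only the definitions in \S2.1 and the statement of Proposition \ref{light}.

\section{Colorings and covers}

We prove the theorem for affine hyperplanes, as the induction requires. For a family of vectors $(v_e)_{e\in E}$ and $A\subseteq E$, let $\sn A$ be the span of the $v_e$ with $e\in A$. We fix $C=\exp(650)$.

\begin{theorem}\label{main}
Let $d\ge2$ and $q\ge Cd\log d$. Let $H_e=\{x:v_e(x)=b_e\}$, $e\in E$, be $N$ affine hyperplanes of $\F_q^n$, not necessarily distinct. Assume that $|A|\le d\dim\sn A$ for all $A\subseteq E$. Then at least $(1-C/q)^Nq^n$ points lie on none of the $H_e$.
\end{theorem}

The inequality in the introduction is the case $b_e=0$.

A cover of $\F_q^n$ by affine hyperplanes is \emph{irredundant} if each hyperplane has a \emph{private} point, that is, a point on no other one. Let $f_q(n)$ be the least size of an irredundant cover whose linear parts span all linear forms.

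\begin{theorem}\label{covers}
For every prime power $q$ and every $n\ge1$,
\[
f_q(n)\ \ge\ \frac{qn}{2C\log q}.
\]
\end{theorem}

Both theorems are proved in \S4. The examples below show that they are sharp. The first is classical (see also \cite{J}), and the second imitates Haj\'os' construction for graphs.

\begin{examples}
(1) The projective geometry of rank $k$ over $\F_q$ has critical exponent $k$, and its density is
\[
d_k=(1+q+\dots+q^{k-1})/k .
\]
In particular, the binary geometry of rank $k+1$ has density less than $2^{k+1}/(k+1)$, and it has no coloring over the field with $2^k$ elements. So $d\log d$ is the right order in Theorem \ref{main}.

(2) Let $q=p^k$ with $p$ prime. The linear hyperplanes of $\F_q^{k+1}$ defined over $\F_p$ cover the space, since any $k+1$ elements of $\F_q$ are dependent over $\F_p$. A subfamily of rank at most $k$ does not cover, since the forms in a basis of it can be given values independent over $\F_p$. Passing to an irredundant subcover, we get $f_q(k+1)<2q$.

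Now take irredundant spanning covers of $\F_q^a$ and $\F_q^b$, and choose members $\{\alpha=0\}$ and $\{\beta=0\}$ of them. On the product, keep all the other members and add $\{\alpha+\beta=0\}$. This is a cover, and pairs of private points show that it is irredundant. It is also spanning. Indeed, the linear part of $\alpha$ is spanned by the other linear parts in its cover, for otherwise a private point could be moved off $\{\alpha=0\}$ without entering another hyperplane; and likewise for $\beta$. Hence $f_q$ is subadditive, and with Theorem \ref{covers},
\[
\frac{q}{2C\log q}\ \le\ \lim_{n\to\infty}\frac{f_q(n)}n\ \le\ \frac{2q}{k+1}.
\]
In each fixed characteristic the two bounds have the same order.
\end{examples}

\begin{corollary}
For $d\ge2$, let $c_q(d)$ be the largest critical exponent of a matroid of density at most $d$ represented over $\F_q$. Then
\[
-2\ \le\ c_q(d)-\log_q(d\log d)\ \le\ 1+\log_qC .
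\]
\end{corollary}

\begin{proof}
For the upper bound apply Theorem \ref{main} over $\F_{q^k}$, where $k$ is the least integer with $q^k\ge Cd\log d$. For the lower bound take the largest $k$ with $d_k\le d$ in Example (1). From $d_{k+1}>d$ we get $2q^k>(k+1)d$. So $q^k>d$, whence $k>\log d/\log q\ge(\log d)/q$. Therefore $q^{k+2}\ge2q^{k+1}>d\log d$.
\end{proof}

\begin{corollary}
Let $A_1,\dots,A_d$ be invertible $n\times n$ matrices over $\F_q$, with $d\ge2$ and $q\ge Cd\log d$. Then for some $x$ no $A_ix$ has a zero coordinate. Hence $Q(d)=\Theta(d\log d)$.
\end{corollary}

\begin{proof}
The rows form $d$ independent sets, so Theorem \ref{main} applies. The lower bound on $Q(d)$ is Jafari's, quoted in the introduction.
\end{proof}

In the notation of \cite{A}, suppose that $M$ is represented over $\F_q$ and that all its simplified contractions have density at most $d$, where $d\ge2$. Then for every power $m\ge Cd\log d$ of $q$, the divisor $\overline S(m)=\sum_x\chi(M/x,m)H_x$ lies in the interior of the cone spanned by the $H_x$.

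\section{A good projection}

In this section $V$ is a finite-dimensional vector space over $\F_q$, and $(v_e)_{e\in E}$ is a finite family of nonzero vectors in $V$. For a subspace $X$ we write
\[
e\sim_Xf\quad\text{if}\quad X+\F_qv_e=X+\F_qv_f .
\]
The classes of this relation are the \emph{$X$-classes}. The set of $e$ with $v_e\in X$ is the \emph{zero class}.

We write $\Prob_t$ and $\Ex_t$ for probability and expectation when $R\subseteq E$ contains each index independently with probability $t$. A family of subsets of $E$ is \emph{decreasing} if it is closed under taking subsets. The probability of such a family is non-increasing in $t$. Harris' inequality \cite{H} states that $\Prob_t(\mathcal A\cap\mathcal B)\ge\Prob_t(\mathcal A)\Prob_t(\mathcal B)$ for decreasing $\mathcal A$ and $\mathcal B$.

\subsection{Light families}
Fix a real number $D\ge10$. Let $R\subseteq E$, and let $Y\subseteq W$ be subspaces. A \emph{certificate} for $(R;W,Y)$ is a function $x:E\to(0,1]$ such that, for all $J\subseteq R$ and $e,f\in E$:
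\begin{itemize}
\item[(a)] if $v_e\in\sn J+W$ and $v_e\notin\sn J+Y$, then $x_e\le\frac1{4D}$;
\item[(b)] if $e\sim_{\sn J+W}f$ and $e\not\sim_{\sn J+Y}f$, then $x_e+x_f\le1+\frac1{4D}$.
\end{itemize}
Its \emph{cost} is $\sum_e\log(1/x_e)$. A cheap certificate says that dividing by $W$ rather than $Y$ creates few new coincidences, whichever part of $R$ has been contracted.

A certificate for $R$ is also one for every subset of $R$. The product of a certificate for $(R;W,Y)$ and a certificate for $(R;Y,0)$ is a certificate for $(R;W,0)$, and the costs add.

Let $\mathcal G(W)$ be the decreasing family of those $R$ such that $\sn R\cap W=0$ and $(R;W,0)$ has a certificate of cost at most $2D\dim W$. We call the family $(v_e)$ \emph{$D$-light} if
\[
\Prob_{1/D}(\mathcal G(W))\ \ge\ \exp(-64\dim W)\qquad\text{for every subspace }W\subseteq V .
\]
A subfamily of a $D$-light family is $D$-light.

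\begin{proposition}\label{light}
Let $d\ge2$ and $D=300\,d\log d$. Assume that $V\ne0$ and $|E|\le d\dim V$. Then there is a subspace $K\ne V$ such that the images in $V/K$ of the vectors $v_e\notin K$ form a $D$-light family.
\end{proposition}

The rest of the section proves this proposition.

\subsection{The center of projection}
Call a subspace $X$ \emph{closed} if every $X$-class other than the zero class has fewer than $D$ elements. The space $V$ is closed. So is the intersection of two closed subspaces $X$ and $X'$, because a nonzero $(X\cap X')$-class lies in a nonzero $X$-class or in a nonzero $X'$-class. Hence each $X$ lies in a smallest closed subspace $\overline X$. We reach $\overline X$ from $X$ by repeatedly adjoining a vector from a nonzero class with at least $D$ elements.

If $v_e\notin X$, let $m_X(e)$ be the minimum of $2D$ and the size of the $X$-class of $e$. If $v_e\in X$, let $m_X(e)=8D^2$. Then $m_X(e)$ is non-decreasing in $X$. Put
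\[
\theta(X)=\frac1D\sum_{e\in E}\log m_X(e)-\dim X .
\]
Each step from $X$ to $\overline X$ raises the dimension by one, and at least doubles $D$ or more of the $m_X(e)$. Thus
\begin{equation}\label{closure}
\theta(\overline X)\ge\theta(X).
\end{equation}

We choose $K$ to maximize
\[
G(K)=\frac78\dim K+D\int_{1/D}^{2/D}\Ex_t\,\theta\bigl(\overline{K+\sn R}\bigr)\,dt .
\]
By \eqref{closure} we have $\theta(\overline{\sn R})\ge-|R|$, so $G(0)\ge-2|E|/D$. Also $G(V)=|E|\log(8D^2)/D-\frac18\dim V$. Since $5+2\log D\le26\log d$, we find
\[
G(0)-G(V)\ \ge\ \Bigl(\frac18-\frac{26}{300}\Bigr)\dim V\ >\ 0 .
\]
So $K\ne V$.

From now on we replace $V$ by $V/K$ and discard the indices with $v_e\in K$. For subspaces containing $K$, this does not affect closures or the remaining $m_X(e)$, and it changes $\theta$ by a constant.

Fix a subspace $W$ of the new $V$, of dimension $k\ge1$. For $R\subseteq E$ put
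\[
S=\overline{\sn R},\qquad Y(R)=W\cap S,\qquad
x_e=\frac{m_S(e)}{m_{S+W}(e)},\qquad g(R)=\sum_e\log\frac1{x_e}.
\]
By \eqref{closure},
\[
\theta\bigl(\overline{W+\sn R}\bigr)=\theta(\overline{S+W})\ \ge\ \theta(S+W)=\theta(S)+\frac{g(R)}D-k+\dim Y(R).
\]
Enlarging the center by $W$ does not increase $G$. Therefore
\begin{equation}\label{average}
D\int_{1/D}^{2/D}\Ex_t\Bigl[\frac gD+\dim Y\Bigr]\,dt\ \le\ \frac k8 .
\end{equation}

\begin{lemma}\label{cert}
The function $x$ is a certificate for $(R;W,Y(R))$, of cost $g(R)$.
\end{lemma}

\begin{proof}
Write $Y=Y(R)$. For $J\subseteq R$ we have $\sn J\subseteq S$, and so
\[
S\cap(\sn J+W)=\sn J+Y .
\]
Every $v_e\in(S+W)\setminus S$ has $x_e\le2D/8D^2=1/(4D)$. This gives (a).

For $e,f$ as in (b), there is $c\ne0$ such that $u=v_e-cv_f$ lies in $\sn J+W$. Then $u\notin\sn J+Y$, so $u\notin S$. If $v_f\in S+W$, then $v_e\in S+W$ as well. The two vectors are not both in $S$, so one of $x_e,x_f$ is at most $1/(4D)$, and (b) holds.

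Suppose $v_f\notin S+W$; then $v_e\notin S+W$ too. A relation $v_e-c'v_f\in S$ would force $c'=c$ and $u\in S$. Hence $e$ and $f$ lie in different nonzero $S$-classes, of sizes $a,b<D$. Both classes lie in one $(S+W)$-class. So $x_e\le a/(a+b)$ and $x_f\le b/(a+b)$, and again (b) holds.
\end{proof}

\subsection{From an average to a probability}
By \eqref{average}, the subspace $Y(R)$ tends to be much smaller than $W$. To argue by induction we must replace it by a subspace that does not depend on $R$.

We write $\KL(\nu\|\rho)=\sum\nu\ln(\nu/\rho)$ for relative entropy. The next lemma bounds information by influences, in the manner of the edge-isoperimetric inequality on the cube. Given a function $Y$ of $R$, call $e$ \emph{pivotal} if $Y(R\cup e)\ne Y(R\setminus e)$, and put
\[
I(t)=\sum_e\Prob_t(e\text{ is pivotal}).
\]

\begin{lemma}\label{thin}
Let $R$ have law $\Prob_t$, where $0<t<1$. There is a random subset $R'\subseteq R$ such that, if $\nu_y$ denotes the law of $R'$ given $Y(R)=y$, then
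\[
\Ex\,\KL(\nu_{Y(R)}\|\Prob_t)\ \le\ I(t)\ln\frac1{1-t}.
\]
\end{lemma}

\begin{proof}
Order $E$, and let $R_{<e}$ be the part of $R$ preceding $e$. Conditionally on $Y(R)$ and $R_{<e}$, let $\pi_e$ be the probability that $e\in R$, and let $u_e$ be the probability that $e$ is pivotal. The event that $e$ is not pivotal and that $Y(R)$ and $R_{<e}$ take given values depends only on $R\setminus e$. Hence $\pi_e\ge t(1-u_e)$.

Keep each $e\in R$ in $R'$ with probability $\min(1,t/\pi_e)$, using fresh randomness. Given $Y(R)$, $R_{<e}$ and $R'_{<e}$, the probability that $e\in R'$ is then $s_e=\min(\pi_e,t)$, which lies in $[t(1-u_e),t]$.

Let $\phi(s)$ be the relative entropy of a coin of bias $s$ with respect to a coin of bias $t$. This function is convex, with $\phi(t)=0$ and $\phi(0)=\ln\frac1{1-t}$. So $\phi(s_e)\le u_e\phi(0)$. By the chain rule and convexity,
\[
\Ex\,\KL(\nu_{Y(R)}\|\Prob_t)\ \le\ \sum_e\Ex\,\phi(s_e)\ \le\ \phi(0)\,I(t).\qedhere
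\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{light}]
We prove $\Prob_{1/D}(\mathcal G(W))\ge\exp(-64k)$ by induction on $k=\dim W$. For $k=0$ take the certificate $x\equiv1$.

Let $k\ge1$. The subspace $Y(R)$ increases with $R$, so
\[
\frac{d}{dt}\Ex_t\dim Y=\sum_e\Ex_t\bigl[\dim Y(R\cup e)-\dim Y(R\setminus e)\bigr]\ \ge\ I(t).
\]
Thus $\int_{1/D}^{2/D}I(t)\,dt\le k$. Together with \eqref{average}, this gives $t\in[1/D,2/D]$ such that
\[
8\,\Ex_t\Bigl[\frac gD+\dim Y\Bigr]+\frac{I(t)}D\ \le\ 2k .
\]
Fix this $t$. As $t\le\frac15$, we have $\ln\frac1{1-t}\le\frac5{2D}$. So the expectation in Lemma \ref{thin} is at most $5k$. Moreover the function
\[
h(y)=\Ex_t\Bigl[\frac g{Dk}\Bigm|Y=y\Bigr]+\frac{\dim y}k
\]
satisfies $\Ex_th(Y)\le\frac14$. Since $\frac12+\frac13<1$, Markov's inequality yields a value $y$ of $Y$ with
\[
h(y)\le\tfrac12\qquad\text{and}\qquad\KL(\nu_y\|\Prob_t)\le15k .
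\]
In particular $\dim y\le k/2$, and $\Prob_t(g\le Dk\mid Y=y)\ge\frac12$.

Let $\mathcal B$ be the decreasing family of those $R$ such that $\sn R\cap W\subseteq y$ and $(R;W,y)$ has a certificate of cost at most $Dk$. If $Y(R)=y$ and $g(R)\le Dk$, then $R\in\mathcal B$ by Lemma \ref{cert}, and hence $R'\in\mathcal B$. So $\nu_y(\mathcal B)\ge\frac12$. Restricting the two measures to the partition into $\mathcal B$ and its complement gives
\[
15k\ \ge\ \KL(\nu_y\|\Prob_t)\ \ge\ \tfrac12\ln\frac1{\Prob_t(\mathcal B)}-\ln2 .
\]
Therefore $\Prob_{1/D}(\mathcal B)\ge\Prob_t(\mathcal B)\ge\exp(-32k)$.

Finally $\mathcal B\cap\mathcal G(y)\subseteq\mathcal G(W)$, because the costs add up to at most $Dk+2D\dim y\le2Dk$. By Harris' inequality and induction,
\[
\Prob_{1/D}(\mathcal G(W))\ \ge\ \exp(-32k-64\dim y)\ \ge\ \exp(-64k).\qedhere
\]
\end{proof}

\section{Counting flats by random deletion and contraction}

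Let $\Omega$ be an affine space over $\F_q$, and let $V$ be its space of linear forms. Let $(H_e)_{e\in E}$ be hyperplanes of $\Omega$ whose linear parts $v_e$ form a $D$-light family. We put $\kappa=\exp(160)$.

All affine subspaces are nonempty. For such a subspace $L$, let $L^\perp\subseteq V$ consist of the forms constant on $L$, and let $r(L)=\dim L^\perp$. For $J\subseteq E$ put $H_J=\bigcap_{e\in J}H_e$. The \emph{flats} are the nonempty $H_J$, including $H_\emptyset=\Omega$. For a flat $X$ put
\[
E_X=\{e:H_e\supseteq X\},\qquad \mu(X)=\sum_{J:\,H_J=X}(-1)^{|J|}.
\]

We shall often use the following facts. If $H_e$ meets $L$ and $v_e\in L^\perp$, then $H_e\supseteq L$. If $v_e\notin L^\perp$, the \emph{trace} $H_e\cap L$ is a hyperplane of $L$. Two such traces with a common point are equal if and only if $e\sim_{L^\perp}f$.

A flat $Z$ is \emph{separate} from $L$ if $Z^\perp\cap L^\perp=0$ and every $H_e$ containing $L\cap Z$ contains $L$ or $Z$.

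\subsection{A random flat}
Consider the following process. Its state is a flat $T$, initially $\Omega$, together with a set of \emph{used} indices, initially empty. Group all indices with $v_e\notin T^\perp$, used or not, according to their traces on $T$. Call the groups \emph{bundles}. A bundle is \emph{live} if it contains an unused index.

At each step we \emph{query} a live bundle $B$ of least cardinality, breaking ties by a fixed rule. Its \emph{representative} is its least unused index, in a fixed order of $E$. We \emph{accept} $B$ with probability
\[
\eta_B=\frac1{\max(D,|B|)},
\]
in which case $T$ is replaced by the common trace of the members of $B$. Otherwise we \emph{reject} $B$. In both cases all members of $B$ become used. When no live bundle is left, the process outputs $T$.

We query small bundles first in order to have the following property.

\begin{lemma}\label{double}
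If $B$ is queried before $B'$, then either $B\cap B'=\emptyset$, or $B\subseteq B'$ and $|B'|\ge2|B|$.
\end{lemma}

\begin{proof}
Equal traces stay equal as $T$ shrinks. So $B'$ is a union of bundles of the earlier time, and if it meets $B$ it contains $B$. The representative of $B'$ is not in $B$. At the earlier time it lay in another live bundle, which had at least $|B|$ elements and is also contained in $B'$.
\end{proof}

\begin{proposition}\label{sample}
Let $X$ be a flat, $L\subseteq X$ an affine subspace, and $W\supseteq L^\perp$ a subspace of $V$ of dimension $k$. With probability at least
\[
|\mu(X)|\,D^{-r(X)}\kappa^{-k},
\]
the output has the form $X\cap Z'$, where $Z'$ is a flat separate from $L$ and $Z'^\perp\cap W=0$.
\end{proposition}

The process itself does not depend on $X$, $L$ or $W$.

\subsection{Proof of Proposition \ref{sample}}
Call a queried bundle \emph{inner} if it meets $E_X$, and \emph{outer} otherwise. At any time let $I$ and $J$ be the sets of representatives of the inner and outer bundles accepted so far. Thus $T=H_I\cap H_J$. We want to preserve the condition
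\begin{equation}\label{star}
\sn J\cap W=0,\quad\text{and }H_J\text{ is separate from }L .
\end{equation}
It holds at the start. Call an outer bundle \emph{dangerous} if accepting it would destroy \eqref{star}, and \emph{safe} otherwise. We consider only runs in which every dangerous bundle is rejected.

\begin{claim}\label{inner}
In such a run $I\subseteq E_X$. Each inner bundle is a full set of indices in $E_X$ with a given trace on $H_I$.
\end{claim}

\begin{proof}
Assume inductively that $I\subseteq E_X$. Let $f$ be in the same bundle as $e\in E_X$. Then $H_f$ contains $T\cap H_e\supseteq L\cap H_J$, and it does not contain $H_J$. By \eqref{star} it contains $L$. So $v_f\in W\cap(X^\perp+\sn J)=X^\perp$, and $f\in E_X$.

Moreover $X^\perp\cap T^\perp=\sn I$, and all hyperplanes of $E_X$ contain the nonempty set $X\cap H_J\subseteq T$. So they are grouped in the same way by their traces on $T$ and by their traces on $H_I$.
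\end{proof}

\begin{claim}\label{danger}
Let $B$ be dangerous and $g\in B$. Then either $v_g\in(\sn J+W)\setminus\sn J$, or there is $f$ with $f\not\sim_{\sn J}g$ such that $H_f$ and $H_g$ cut out the same hyperplane of $L\cap H_J$.
\end{claim}

\begin{proof}
Let $g_0$ be the representative of $B$. Note that $\sn J\subseteq T^\perp\subseteq\sn J+W$. So if $v_{g_0}\in\sn J+W$, the first alternative holds for all $g\in B$.

Otherwise $\sn{J\cup g_0}\cap W=0$. As $B$ is dangerous, some $H_{f_0}$ contains $L\cap H_{J\cup g_0}$ and contains neither $L$ nor $H_{J\cup g_0}$. By \eqref{star}, $H_{f_0}$ does not contain $L\cap H_J$. Hence $f_0$ and $g_0$ have the same trace on $L\cap H_J$, but different traces on $H_J$. In particular $f_0\not\sim_{\sn J}g_0$. Since $L\cap H_J\subseteq T$, every $g\in B$ has that same trace on $L\cap H_J$. One of $f_0$ and $g_0$ now serves as $f$.
\end{proof}

Call a run \emph{good} if it rejects all dangerous bundles and ends with $H_I=X$. A good run has an output of the required form, with $Z'=H_J$.

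Let $(U_e)_{e\in E}$ be independent and uniform in $[0,1]$, and let $R=\{e:U_e\le1/D\}$. Say that a run \emph{follows} $U$ if it rejects all dangerous bundles, and accepts a safe bundle $B$ with representative $g$ exactly when $U_g\le\eta_B$. In such a run $J\subseteq R$ at all times.

\begin{claim}\label{leaves}
For every $U$, exactly $|\mu(X)|$ good runs follow $U$.
\end{claim}

\begin{proof}
The runs that follow $U$ form a binary tree, which branches at the inner bundles. At a node of the tree let $\sigma=\sum(-1)^{|A|}$, summed over the sets $A$ of unused indices in $E_X$ such that $H_{I\cup A}=X$. At the root $\sigma=\mu(X)$.

When an inner bundle $B$ is queried, the terms with $A\cap B=\emptyset$ give the value of $\sigma$ after rejection. By Claim \ref{inner}, the other terms add up to minus its value after acceptance.

An unused index of $E_X$ always lies in a live bundle, because its vector can enter $T^\perp$ only when its bundle is accepted. So at a leaf no such index remains, and $\sigma$ is $1$ for a good run and $0$ otherwise. A good run accepts exactly $r(X)$ inner bundles. Hence $\mu(X)$ is $(-1)^{r(X)}$ times the number of good leaves.
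\end{proof}

\begin{claim}\label{hazard}
If $R\in\mathcal G(W)$, then in every run that follows $U$,
\[
\sum_{B\text{ dangerous}}\eta_B\ \le\ 44k .
\]
\end{claim}

\begin{proof}
Let $x$ be a certificate for $(R;W,0)$ of cost at most $2Dk$. By Lemma \ref{double}, the dangerous bundles of the run form a forest under inclusion. Call one \emph{thin} if it has at most one child. The others can be mapped injectively to leaves that they contain: go to the second child, and from there always to the first child. As $\eta_B$ is non-increasing in $|B|$, it suffices to bound the sum over thin bundles by $22k$.

For thin $B$, let $B^\circ$ be $B$ with its child, if any, removed. The sets $B^\circ$ are pairwise disjoint, and $|B^\circ|\ge|B|/2$. Since $1-x_g\le\log(1/x_g)$, at most $16Dk$ thin bundles satisfy
\[
\sum_{g\in B^\circ}(1-x_g)\ge\tfrac18 .
\]
They contribute at most $16k$ to the sum.

Every other thin $B$ contains an index $g$ with $1-x_g<1/(4|B|)$. In particular $x_g>\frac34$, so (a) excludes the first alternative in Claim \ref{danger}. Let $f(B)$ be the index $f$ given by the second. Then $f\sim_{\sn J+W}g$, and (b) gives
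\begin{equation}\label{small}
x_{f(B)}\ \le\ \frac1{4D}+\frac1{4|B|}\ \le\ \frac1{2\min(D,|B|)}.
\end{equation}

Suppose that $f(B)=f(B')$, with $B$ queried before $B'$. Let $g$ and $g'$ be the chosen indices, and let $J'$ be the value of $J$ when $B'$ is queried. Then $H_g$ and $H_{g'}$ cut out the same hyperplane of $L\cap H_{J'}$, so $g\sim_{\sn{J'}+W}g'$. Since $x_g+x_{g'}>\frac32$, condition (b) forces $g\sim_{\sn{J'}}g'$. So $g$ and $g'$ have the same trace on $H_{J'}$, and $g\in B'$. By Lemma \ref{double}, $|B'|\ge2|B|$.

Now fix $f$ among the indices $f(B)$. The sizes of the bundles with $f(B)=f$ at least double from each to the next. By \eqref{small}, at most $\log(1/x_f)$ of them have $|B|\le D$, and each of these contributes $1/D$. Those with $|B|>D$ contribute at most $2/D$ in all. As $x_f\le\frac12$, the total is at most $3\log(1/x_f)/D$. Summing over $f$ gives at most $6k$, as needed.
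\end{proof}

We can now finish the proof. The probability of a good run $\rho$ is a product $s(\rho)w(\rho)$, where $s(\rho)$ collects the factors from the safe steps and $w(\rho)$ those from the inner and dangerous steps. No index is a representative twice, so $s(\rho)$ is the probability that $\rho$ follows $U$. Hence
\begin{equation}\label{total}
\Prob(\text{the run is good})=\Ex_U\sum_{\rho\text{ good, following }U}w(\rho).
\end{equation}

Suppose that $R\in\mathcal G(W)$, and let $\rho$ be a good run following $U$. Condition (a) with $J=\emptyset$ gives $x_e\le\frac12$ for all $e\in E_X$. So $|E_X|\le2Dk$. The $r(X)$ accepted inner bundles are disjoint subsets of $E_X$, and $\eta_B\ge D^{-1}\exp(-|B|/D)$. They therefore contribute at least $D^{-r(X)}\exp(-2k)$ to $w(\rho)$.

At most $|E_X|$ inner bundles are rejected. With Claim \ref{hazard}, the sum of $\eta_B$ over the rejected inner and dangerous bundles is at most $46k$. Using $1-\eta_B\ge\exp(-2\eta_B)$, we get
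\[
w(\rho)\ \ge\ D^{-r(X)}\exp(-94k).
\]
By lightness, $R\in\mathcal G(W)$ with probability at least $\exp(-64k)$. The proposition now follows from \eqref{total} and Claim \ref{leaves}.\qed

\subsection{Two counts}
Let $Z$ be a flat. The connected components of the matroid $(v_e)_{e\in E_Z}$ define flats $Z_1,\dots,Z_s$, the \emph{components} of $Z$. They satisfy
\[
E_Z=\bigsqcup_iE_{Z_i},\qquad Z^\perp=\bigoplus_iZ_i^\perp .
\]

A component $Z_i$ is \emph{free} from a subspace $W\subseteq V$ if $Z_i^\perp\cap(W+\sum_{j\ne i}Z_j^\perp)=0$. The flat $Z$ is \emph{attached} to $W$ if none of its components is free from $W$.

Next let $L$ be an affine subspace with $L^\perp\cap Z^\perp=0$. If $H_e\supseteq L\cap Z$, then $v_e$ decomposes uniquely in $L^\perp\oplus\bigoplus_iZ_i^\perp$. A component $Z_i$ is \emph{tied} to $L$ if, for some such $e$, the parts of $v_e$ in $L^\perp$ and in $Z_i^\perp$ are both nonzero. The flat $Z$ is \emph{tied} to $L$ if $L^\perp\cap Z^\perp=0$ and all its components are tied to $L$.

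The flat $\Omega$ has no components, so it is always attached and tied.

\begin{corollary}\label{count}
For every subspace $W\subseteq V$ and every affine subspace $L\subseteq\Omega$,
\[
\sum_{X\text{ attached to }W}\frac{|\mu(X)|}{(\kappa D)^{r(X)}}\le\kappa^{\dim W},
\qquad
\sum_{X\text{ tied to }L}\frac{|\mu(X)|}{(\kappa D)^{r(X)}}\le\kappa^{r(L)} .
\]
\end{corollary}

\begin{proof}
For $X$ attached to $W$, apply Proposition \ref{sample} to the triple $(X,\,X,\,W+X^\perp)$. On the event it describes, the output $Z=X\cap Z'$ has $E_Z=E_X\sqcup E_{Z'}$. The components of $Z$ are those of $X$, which are not free from $W$, and those of $Z'$, which are. So $Z$ determines $X$, and the events for different $X$ are disjoint. Their probabilities add up to at most $1$, which gives the first inequality.

For $X$ tied to $L$, use the triple $(X,\,L\cap X,\,L^\perp\oplus X^\perp)$. On the event, every $H_e$ containing $L\cap Z$ contains $L\cap X$ or $Z'$. If $H_e$ contains both $Z$ and $L\cap X$, then
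\[
v_e\in(X^\perp+Z'^\perp)\cap(L^\perp+X^\perp)=X^\perp .
\]
So again $E_Z=E_X\sqcup E_{Z'}$. The components of $Z$ tied to $L$ are exactly those of $X$. The events are again disjoint, and the second inequality follows.
\end{proof}

\section{Points off the hyperplanes}

We keep the assumptions of \S3. For an affine subspace $L$, let $a(L)$ be the proportion of the points of $L$ that lie on no $H_e$ other than those containing $L$. For a flat $Z$ put
\[
P(Z)=q^{-r(Z)}a(Z).
\]
This is the proportion of the points of $\Omega$ that lie on exactly the hyperplanes of $E_Z$. Our aim is to show that $P(\Omega)>0$.

Let $\mathcal K_L$ be the decreasing family of sets $J\subseteq E$ such that:
\begin{itemize}
\item the $v_e$, $e\in J$, are independent modulo $L^\perp$;
\item there are no nonempty $A\subseteq J$ and $f>\max A$ with $H_f\supseteq L\cap H_A$ and $H_f\not\supseteq L$.
\end{itemize}
These are the sets without broken circuits in the arrangement cut out on $L$, and Whitney's formula reads
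\begin{equation}\label{whitney}
a(L)=\sum_{J\in\mathcal K_L}(-1)^{|J|}q^{-|J|}.
\end{equation}
(Expand $a(L)$ by inclusion--exclusion. The sets violating the second condition cancel in pairs, by adding or removing the least possible $f$. The remaining sets $J$ with $L\cap H_J\ne\emptyset$ form $\mathcal K_L$.)

We have $\mathcal K_L\subseteq\mathcal K_\Omega$. The members of $\mathcal K_\Omega$ contained in $E_Z$ form the broken circuit complex of the matroid on $E_Z$. This complex is pure, with $|\mu(Z)|$ facets of size $r(Z)$ \cite[\S7.4]{B}. Consequently
\begin{equation}\label{faces}
\#\{J\in\mathcal K_L:J\subseteq E_Z\}\ \le\ 2^{r(Z)}|\mu(Z)| .
\end{equation}

For independent $J$, the number $q^{-|J|}$ is the sum of $P(Z)$ over the flats with $J\subseteq E_Z$. So \eqref{whitney} becomes
\begin{equation}\label{KS}
a(L)=\sum_ZP(Z)\,\psi_L(Z),\qquad\text{where}\quad\psi_L(Z)=\sum_{J\in\mathcal K_L,\ J\subseteq E_Z}(-1)^{|J|}.
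\end{equation}
Most of the coefficients $\psi_L(Z)$ vanish, and \S3 controls the others.

\begin{lemma}\label{psi}
Let $\delta=1/(2\kappa^2D)$. For every affine subspace $L$,
\[
\sum_Z|\psi_L(Z)|\,\delta^{r(Z)}\ \le\ \kappa^{2r(L)} .
\]
\end{lemma}

\begin{proof}
Write $Z=X\cap Z'$, where $Z'$ is the intersection of the components of $Z$ free from $L^\perp$, and $X$ is the intersection of the others. Then
\[
L^\perp+Z^\perp=(L^\perp+X^\perp)\oplus Z'^\perp ,
\]
and it follows that $X$ is attached to $L^\perp$. We have
\[
\psi_L(Z)=\sum_{\substack{I\subseteq E_X\\ I\in\mathcal K_L}}(-1)^{|I|}
\sum_{\substack{J\subseteq E_{Z'}\\ I\cup J\in\mathcal K_L}}(-1)^{|J|}.
\]
Fix $I$ and put $L_I=L\cap H_I$. Then $L_I^\perp\cap Z'^\perp=0$ and $r(L_I)\le r(L)+r(X)$. We claim that the inner sum vanishes unless $Z'$ is tied to $L_I$.

Suppose that a component $Z_i$ of $Z'$ is not tied to $L_I$, and let $t=\max E_{Z_i}$. Let $H_f\supseteq L_I\cap Z'$, and suppose that $v_f$ has a nonzero part in $Z_i^\perp$. Then $v_f$ has no part in $L_I^\perp$. So $f\in E_{Z'}$, hence $f\in E_{Z_i}$, and $f\le t$.

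It is enough to show that $I\cup J\in\mathcal K_L$ and $t\notin J$ imply $I\cup J\cup t\in\mathcal K_L$, for then the terms cancel in pairs. Put $J_i=J\cap E_{Z_i}$. If $v_t\in\sn{J_i}$, then $A=J_i$ and $f=t$ would contradict $I\cup J\in\mathcal K_L$. So $I\cup J\cup t$ is independent modulo $L^\perp$.

Suppose that $A\subseteq I\cup J\cup t$ and $f$ violate the second condition. Then $t\in A$, so $f>t$. Also $H_f\supseteq L\cap H_A\supseteq L_I\cap Z'$. By the above, $v_f$ has no part in $Z_i^\perp$. Hence $H_f\supseteq L\cap H_{A'}$, where $A'=A\setminus E_{Z_i}$. The set $A'$ is nonempty because $H_f\not\supseteq L$. This contradicts $I\cup J\in\mathcal K_L$, and the claim is proved.

By \eqref{faces}, the inner sum has absolute value at most $2^{r(Z')}|\mu(Z')|$. Since $2\delta\le1/(\kappa D)$, Corollary \ref{count} gives
\[
\sum_{Z'\text{ tied to }L_I}|\mu(Z')|\,(2\delta)^{r(Z')}\ \le\ \kappa^{r(L)+r(X)} .
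\]
By \eqref{faces} again, there are at most $2^{r(X)}|\mu(X)|$ choices of $I$. So the sum in the statement is at most
\[
\kappa^{r(L)}\sum_{X\text{ attached to }L^\perp}|\mu(X)|\,(2\kappa\delta)^{r(X)}.
\]
As $2\kappa\delta=1/(\kappa D)$, Corollary \ref{count} bounds this by $\kappa^{2r(L)}$.
\end{proof}

\begin{proposition}\label{fiber}
If the linear parts of the $H_e$ are $D$-light and $q>2\kappa^4D$, then
\[
a(\Omega)\ \ge\ (1-\kappa^2/q)^{|E|}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the maximum of $P(Z)\delta^{-r(Z)}$ over all flats. It is positive, because the $P(Z)$ add up to $1$. By \eqref{KS} and Lemma \ref{psi}, $a(L)\le\Lambda\kappa^{2r(L)}$ for every $L$. For a flat $Z\ne\Omega$ this gives
\[
P(Z)\,\delta^{-r(Z)}\ \le\ \Lambda\Bigl(\frac{2\kappa^4D}q\Bigr)^{r(Z)}<\ \Lambda .
\]
So the maximum is attained at $\Omega$. Thus $\Lambda=a(\Omega)$, and
\[
a(L)\ \le\ \kappa^{2r(L)}a(\Omega)\qquad\text{for every affine subspace }L.
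\]

In particular, any further hyperplane contains at most a fraction $\kappa^2/q$ of the points that lie on no $H_e$. The same holds for every subfamily of the $H_e$, since subfamilies are $D$-light. The statement follows by removing the hyperplanes from $\Omega$ one at a time.
\end{proof}

Combining this with \S2 gives the statement behind both theorems.

\begin{proposition}\label{reduce}
Let $d\ge2$ and $q\ge Cd\log d$. Let $(H_e)_{e\in E}$ be a nonempty family of affine hyperplanes of $\F_q^n$ with $|E|\le d\dim\sn E$. Then there is a proper subset $E_0$ of $E$ such that
\[
\Bigl|\F_q^n\setminus\bigcup_{e\in E}H_e\Bigr|\ \ge\ \Bigl(1-\frac Cq\Bigr)^{|E\setminus E_0|}\ \Bigl|\F_q^n\setminus\bigcup_{e\in E_0}H_e\Bigr| .
\]
\end{proposition}

\begin{proof}
After dividing by the common kernel of the $v_e$, we may assume that they span the space $V$ of all linear forms. Take $D$ and $K$ from Proposition \ref{light}, and let $E_0=\{e:v_e\in K\}$. Since $K\ne V$, we have $E_0\ne E$.

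Partition $\F_q^n$ into the translates $\Omega$ of the common kernel of $K$. Each $H_e$ with $e\in E_0$ is a union of such translates. The space of linear forms on $\Omega$ is $V/K$. The other $H_e$ cut out hyperplanes of $\Omega$, and their linear parts form a $D$-light family. Moreover
\[
2\kappa^4D=600\exp(640)\,d\log d<q\qquad\text{and}\qquad\kappa^2\le C .
\]
Apply Proposition \ref{fiber} to each $\Omega$ that misses the hyperplanes of $E_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis passes to subfamilies. So the theorem follows from Proposition \ref{reduce} by induction on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{covers}]
Put $d=q/(C\log q)$. If $d<2$, the bound follows from $f_q(n)\ge n$. Otherwise $q\ge Cd\log d$. If a cover with spanning linear parts had at most $dn$ members, then by Proposition \ref{reduce} a proper subfamily would already cover $\F_q^n$. So $f_q(n)>dn$.
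\end{proof}

\begin{remark}
The logarithm enters at one place, the choice of $D$ in \S2.2: a class can double about $\log D$ times before it is absorbed. Example (1) shows that this loss is real in small characteristic. For prime fields, a conjecture of Moghaddamzadeh reported in \cite{J} predicts that $\chi(M,p)>0$ whenever $M$ is represented over $\F_p$ and $p\ge2\lceil d(M)\rceil$. Theorem \ref{main} gives this up to a factor $O(\log d)$. Our argument does not see the characteristic, so it cannot remove that factor.
\end{remark}

\begin{thebibliography}{N-P-T}

\bibitem[A]{A} P. Aluffi, \emph{A blow-up construction and graph coloring}, Discrete Math. 145 (1995), 11--35.

\bibitem[A-T]{AT} N. Alon and M. Tarsi, \emph{A nowhere-zero point in linear mappings}, Combinatorica 9 (1989), 393--395.

\bibitem[B]{B} A. Bj\"orner, \emph{The homology and shellability of matroids and geometric lattices}, in: Matroid Applications (N. White, ed.), Cambridge Univ. Press, 1992.

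\bibitem[C-R]{CR} H. Crapo and G.-C. Rota, \emph{On the Foundations of Combinatorial Theory: Combinatorial Geometries}, MIT Press, 1970.

\bibitem[E-S-T]{EST} P. Easo, F. Severo and V. Tassion, \emph{Counting minimal cutsets and $p_c<1$}, arXiv:2412.04539.

\bibitem[E]{E} J. Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards 69B (1965), 67--72.

\bibitem[H]{H} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. 56 (1960), 13--20.

\bibitem[Jae]{Jae} F. Jaeger, \emph{Flows and generalized coloring theorems in graphs}, J. Combin. Theory Ser. B 26 (1979), 205--216.

\bibitem[Jaf]{J} A. Jafari, \emph{A nowhere-zero point for several linear mappings simultaneously}, arXiv:2608.23647.

\bibitem[K-S]{KS} J. Koml\'os and E. Szemer\'edi, \emph{Topological cliques in graphs II}, Combin. Probab. Comput. 5 (1996), 79--90.

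\bibitem[N-P-T]{NPT} J. Nagy, P. P. Pach and I. Tomon, \emph{Hyperplane covers of finite spaces and applications}, Trans. Amer. Math. Soc. 379 (2026); see also arXiv:2111.13658.

\bibitem[R]{R} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem[So]{So} A. D. Sokal, \emph{Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions}, Combin. Probab. Comput. 10 (2001), 21--77.

\bibitem[Sz]{Sz} B. Szegedy, \emph{Coverings of abelian groups and vector spaces}, J. Combin. Theory Ser. A 114 (2007), 20--34.

\end{thebibliography}

\end{document}
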